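# The null cone and the analytic Langlands correspondence for SO(3) over the real numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analytic Langlands correspondence over $\mathbb R$ for $PGL_2$-bundles without real points, on every real curve of genus at least two. This covers all real bundles when the curve has no real points, and the compact form $SO(3)$ otherwise. The Hecke operators have simple joint spectrum. Their eigenvalues are exactly the solutions of a Liouville equation on the quotient of the curve by complex conjugation that vanish on the boundary. Each solution defines an oper, which is the corresponding eigenvalue of the quantum Hitchin Hamiltonians.

The proof uses a null cone, which describes two colliding Hecke modifications and also appears in Bernstein and Subag's model of the hydrogen atom, together with a base change identity for traces.

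## 1. Introduction

### 1.1 Overview

Let $X$ be a compact Riemann surface of genus $g\ge2$ with an antiholomorphic involution $\tau$. The fixed set $C$ consists of $r\ge0$ circles $C_1,\dots,C_r$, called ovals. It is the boundary of $Y=X/\tau$.

Etingof, Frenkel and Kazhdan [EFK1, EFK2], building in part on Teschner [Te], posed the problem of diagonalizing Hecke operators on the $L^2$ space of the moduli of bundles on a curve over a local field. Over $\mathbb R$, conjectural answers were given by Gaiotto and Witten [GW, §6] and in [EFK4, §4]. For $r=0$ the spectrum should consist of the opers whose local systems descend to $Y$. For $r>0$ each oval should impose a further condition. There are three difficulties.

- The Hecke operators have singular kernels, and the Hitchin Hamiltonians have no evident self-adjoint domain.
- The conditions at the ovals have to be derived from the operators.
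- One must construct an eigenfunction from every admissible oper. Separation of variables uses reductions to a Borel subgroup, and $SO(3)$ has no real Borel subgroup.

We solve the problem for $PGL_2$-bundles whose structure group is compact along every oval.

Our argument has a parallel in an idea of Bernstein and Subag [BS]. They replace the configuration space $\mathbb R^3$ of the hydrogen atom by the cone $x^2+y^2+z^2=w^2$ with its canonical measure. The radius becomes a coordinate, and smoothness takes over the role of boundary conditions.

The same cone parametrizes pairs of Hecke modifications at two points $z\pm w$. The Hitchin Hamiltonian is the Laplacian at the vertex. Smoothness on the complex cone forces the Liouville equation for Hecke eigenvalues, and proves completeness of the eigenfunctions. When a point meets its conjugate on an oval, the Lorentzian cone itself appears and gives the boundary behaviour.

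To our knowledge, earlier descriptions of the spectrum over $\mathbb R$ were proved only for tori and for $\mathbb P^1$ with parabolic points [EFK3, EFK4]. Recent related work treats genus zero over $\mathbb C$ [AT], discreteness of real opers [DW], and square integrability over non-archimedean fields [KP].

Several ideas are borrowed. A Wronskian relation for Hecke operators appears in [GW]. Our maximum principle is that of Ahlfors [Ah], and our orthogonality relation is close to Faltings' transversality argument [Fa]. Comparing a trace with a twisted trace is the method of Saito, Shintani and Langlands [La], and we describe the traces by spectral curves as in [FN]. The Appendix adapts Drinfeld's construction [Dr]. Its uniqueness argument follows [AT].

### 1.2 Structure of the paper and main results

#### 1.2.1 The Hilbert space

We regard a $PGL_2$-bundle as a ruled surface $P=\mathbb P(E)$ over $X$. Let $\mathcal B$ be the manifold of stable bundles without automorphisms. It has dimension $n=3g-3$ and carries the involution $\sigma P=\tau^*\overline P$.

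If $\sigma P\cong P$, then $\tau$ lifts uniquely to an antiholomorphic involution of $P$. Let $\mathcal B_c\subset\mathcal B^\sigma$ be the open and closed subset where this lift has no fixed points. For $r=0$ it is all of $\mathcal B^\sigma$.

Along $C$, such a bundle has structure group $SO(3)$. Adding a spin structure on $P|_C$ gives a $2^r$-sheeted cover of $\mathcal B_c$, with deck involutions $\theta_1,\dots,\theta_r$. Let $\boldsymbol H_{\mathbb R}$ be the space of square integrable half-densities on this cover.

#### 1.2.2 The operators

Section 2 studies integrals on the cone. Section 3 defines the Hecke operators $R_z$, $z\in X\setminus C$, which modify a bundle at $z$ and $\tau z$. It also obtains the quantum Hitchin Hamiltonians $\mathcal T(z)$ from the cone.

#### 1.2.3 The Liouville equation

Let $K$ be the canonical bundle of $X$. Let $\operatorname{Liou}(Y)$ be the set of real sections $\beta$ of $|K|^{-1}$ on $Y$, smooth up to the boundary, such that
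$$|\beta_z|^2-\beta\beta_{z\bar z}=1,\qquad \beta|_{\partial Y}=0 .$$
In Section 4 we show that each $\beta$ is annihilated by a unique oper $\partial_z^2+t_\beta$ on $X$.

#### 1.2.4 The spectrum

Section 5 proves the trace identity, and Section 6 deduces the main result.

**Theorem.** *Let $(X,\tau)$ be any real curve of genus at least two.*

1. *The $R_z$ are commuting compact self-adjoint operators. The space $\boldsymbol H_{\mathbb R}$ has an orthonormal basis $\{\psi_\beta\}$ indexed by $\operatorname{Liou}(Y)$, with $R_z\psi_\beta=\beta(z)\psi_\beta$.*
2. *The eigenvalue of $\theta_i$ on $\psi_\beta$ is the sign of $\beta$ near $C_i$. Thus the spectrum in $L^2(\mathcal B_c)$ consists of the solutions that are positive near $\partial Y$.*
3. *We have $\mathcal T(z)\psi_\beta=t_\beta(z)\psi_\beta$ as distributions. The action of the Hamiltonians on test half-densities extends to a self-adjoint action on a Schwartz space containing all $\psi_\beta$.*

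#### 1.2.5 Concluding remarks

We do not treat bundles with structure group $PGL_2(\mathbb R)$ along some oval.

As an auxiliary input we need the spectrum over $\mathbb C$, with a sign twist. We know no published proof of it in this genus, so the Appendix supplies one. Statements are cited by the number of their subsection.

## 2. The null cone

In this section we study integrals over the level sets of the radial coordinate. For a complex coordinate $z$, we write $|dz|^2$ for $\pi^{-1}$ times Lebesgue measure.

### 2.1 The complex cone

On $\mathfrak{sl}_2(\mathbb C)$ put
$$Q(\xi)=\xi_{11}^2+\xi_{12}\xi_{21},\qquad \Box=\partial_{11}^2+4\partial_{12}\partial_{21},\qquad \eta=d\xi_{11}\wedge d\xi_{12}/\xi_{12}.$$
Up to a constant, $dw\wedge\eta$ is the canonical form of the cone $Q(\xi)=w^2$. For a Schwartz function $h$ set
$$O_h(w)=\int_{Q=w^2}h\,|\eta|^2=\int_{SU(2)}\int_{\mathbb C}h\Big(k\begin{pmatrix}w&b\\0&-w\end{pmatrix}k^{-1}\Big)|db|^2dk ,$$
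where $dk$ has mass one. The second expression shows that $O_h$ is smooth.

**Lemma.** *We have $\partial_w\partial_{\bar w}O_h(0)=-2h(0)$ and $\partial_w^2O_h=O_{\Box h}$.*

*Proof.* If $h$ vanishes near $0$, then $O_h$ is a smooth function of $w^2$. Hence the distribution $h\mapsto\partial_w\partial_{\bar w}O_h(0)$ is supported at $0$. It is invariant under dilations of $h$, so it is a multiple of $h(0)$. For $h=e^{-\operatorname{tr}\xi\xi^*}$ we have $O_h=e^{-2|w|^2}$, which gives the constant.

For the second identity, integrate against an even test function $\chi(w)$ vanishing near $0$. Up to a constant, $\int O_h\chi=\int h\,\chi(w)|w|^{-2}$ on $\mathfrak{sl}_2(\mathbb C)$, where $w=\sqrt Q$. Now integrate by parts and use $w\,\Box(\chi/w)=\partial_w^2\chi$. ∎

These identities are classical: they are Harish-Chandra's limit formula and the radial part of the Laplacian. The operator $w\Box$ is the second order part of the Schrödinger family of [BS].

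### 2.2 The Lorentzian cone

For $\xi\in\mathfrak{su}(2)$ and $w=iu$, the cone becomes $|\xi|^2=u^2$, where $|\xi|^2=\det\xi$. In spherical coordinates $|\eta|=|u|\,|d\cos\vartheta\,d\varphi|$. So $(2\pi)^{-1}|\eta|$ is the invariant measure of mass $2|u|$ on the sphere $|\xi|=|u|$.

## 3. Hecke operators and the cone

In this section we define the operators and describe their collisions.

### 3.1 The operators

Write $\lambda(\mathcal F)=\det H^0(\mathcal F)\otimes\det H^1(\mathcal F)^{-1}$. The lines $\lambda_P=\lambda(\operatorname{ad}P)$ form the canonical bundle of the moduli stack. Half-densities are sections of $|\lambda|$ on $\mathcal B$, and of $|\lambda|^{1/2}$ on $\mathcal B_c$.

A point $\ell\in P_x$ defines the subsheaf $E'\subset E$ of sections whose value at $x$ lies in $\ell$. Put $P'=\mathbb P(E')$ and $\ell'=\ker(E'_x\to E_x)$. Let $T,T'$ be the tangent lines to $P_x,P'_x$ at $\ell,\ell'$. Then $T\otimes T'=K_x^{-1}$.

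The sheaf $\mathfrak a=\operatorname{ad}P\cap\operatorname{ad}P'$ has quotient $T$ in $\operatorname{ad}P$ and quotient $T'$ in $\operatorname{ad}P'$. This gives the Beilinson–Drinfeld isomorphisms
$$\lambda_{P'}=\lambda_P\otimes T^{-2}\otimes K_x^{-1},\qquad \lambda_P\otimes\lambda_{P'}=\lambda(\mathfrak a)^2\otimes K_x^{-1}.\tag{1}$$
The first one defines operators with values in $|K|^{-1}$:
$$H_x\phi(P)=\int_{\ell\in P_x}\phi(P'),\qquad R_z\phi(P)=\int_{\ell\in P_z}\phi(P_{\ell,\tau\ell}).$$
Here $H_x$ acts on half-densities on $\mathcal B$. In the second formula, $P_{\ell,\tau\ell}$ is the modification at both $\ell$ and $\tau\ell$, and it inherits the spin structure of $P$.

In each degree parity the stack of pairs $(P,\ell)$ is irreducible, so the modified bundle lies in $\mathcal B$ almost everywhere. This also holds on real loci, where proper subvarieties have measure zero.

The canonical bundle of the stack of pairs is $\lambda(\mathfrak a)$. The second isomorphism in (1) therefore shows that the kernels are symmetric. They are also nonnegative. By Tonelli's theorem, each of the two families commutes on nonnegative half-densities.

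### 3.2 A sign twist

For a line bundle $L$ on $X$, let $\epsilon(L)$ be the real line generated by symbols $[u]$, where $u$ is a continuous frame of $L|_C$, subject to
$$[hu]=(-1)^{\operatorname{wind}h}[u].$$
The winding number is summed over the ovals. This construction is multiplicative, and $\epsilon(L^2)$ is canonically trivial. Hence $\epsilon(\det E)$ depends only on $P$.

Let $\boldsymbol H^\epsilon$ be the $L^2$ space of half-densities on $\mathcal B$ with values in $\epsilon(\det E)$. On it, $H_x$ takes values in $|K_x|^{-1}\otimes\epsilon_x$, where $\epsilon_x=\epsilon(\mathcal O(x))$. The section $1$ of $\mathcal O(x)$ trivializes the flat bundle $\epsilon$ on $X\setminus C$, and this trivialization changes sign across $C$.

Conjugation of frames makes $\sigma$ a unitary involution of $\boldsymbol H^\epsilon$, with $\sigma H_x\sigma=H_{\tau x}$ for $x\notin C$. In §§3.3, 4.1, 4.2, 5.1 and the Appendix, $\epsilon$ may also be replaced by the trivial twist.

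### 3.3 The collision of two modifications

Fix a coordinate $\zeta$ on a disc, and put $x=z-w$, $y=z+w$. A double modification of $P\in\mathcal B$ is a flag $E''\subset E'\subset E$. The sheaves $E''$ form a smooth Quot scheme $\mathcal Q$ with a proper map to $X^{(2)}$. Call the points $E(-z)$ its *vertices*.

Away from the vertices this map is a submersion, and $E'$ is determined by $E''$ and the ordered pair $(x,y)$. There we let $\eta$ be any local generator of the relative canonical bundle.

Near the vertices, a frame $e_1,e_2$ of $E$ gives the chart
$$E''=(\zeta-z-\xi)E,\qquad \xi\in\mathfrak{sl}_2(\mathbb C),\qquad Q(\xi)=w^2 .$$
There we take $\eta$ from §2.1.

**Claim.** *In a local frame of $\lambda_{P''}$, the composite of the two isomorphisms (1) is $G\eta^2$, where $G^2$ is a nowhere vanishing holomorphic function on $\mathcal Q$. At a vertex, under $P''=P$, we have $|G|=1$.*

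*Proof.* Near the vertices the flags are covered by $GL_2$-translates of the chart
$$E'=\langle v,(\zeta-x)e_2\rangle,\qquad E''=\langle(\zeta-y)v,\ (\zeta-x)e_2+bv\rangle,\qquad v=e_1+ae_2 .$$
Here $\xi_{11}=w+ab$ and $\xi_{12}=-b$, so $\eta=da\wedge db$. Thus in all cases $\eta$ generates the relative canonical bundle of the flag space, and $G$ is an invertible holomorphic function on that space.

Modifications at distinct points are independent, so exchanging $x$ and $y$ preserves $G^2$. By Riemann's extension theorem, $G^{\pm2}$ descend to $\mathcal Q$.

At a vertex the second modification undoes the first. Both isomorphisms come from the same sheaf $\mathfrak a$, and $T\otimes T'=K_x^{-1}$ sends $\partial_a\otimes\partial_b$ to $\partial_\zeta$. Hence $|G|=1$. ∎

So near a vertex the integrand of $H_xH_y\phi(P)$ is $h_\phi(\xi)|\eta|^2$, with $h_\phi$ smooth and $h_\phi(0)=\phi(P)$. Define
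$$\mathcal T(z)\phi(P)=-\tfrac14\Box h_\phi(0).$$
This construction works in any family of bundles. It gives a global holomorphic differential operator on half-forms on the moduli stack.

The derivative of $\xi\mapsto P''$ is dual to evaluation of Higgs fields at $z$. So the symbol of $\mathcal T(z)$ is a nonzero multiple of Hitchin's Hamiltonian. By [BD], operators with these symbols generate the algebra of global differential operators on each component.

For $R_xR_y$ we apply the Claim at both $z$ and $\tau z$, and obtain an integrand of the same form. The operator $\Box$ does not differentiate the conjugate modification. It therefore yields the restriction of $\mathcal T(z)$ to the real locus.

**Proposition.** *Let $\mathcal U\subset\mathcal B$ be an open set such that $H_x|\phi|\in L^2$ for all $x$ and all $\phi\in C_c^\infty(\mathcal U)$. For $\phi,\psi\in C_c^\infty(\mathcal U)$, the map $x\mapsto H_x\phi$ is smooth, and $F=\langle H_{z+w}\phi,H_{z-w}\psi\rangle$ satisfies*
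$$\partial_w\partial_{\bar w}F|_{w=0}=-2\langle\phi,\psi\rangle,\qquad \partial_w^3\partial_{\bar w}F|_{w=0}=8\langle\mathcal T(z)\phi,\psi\rangle .\tag{2}$$
*The same statement holds for $R_x$ on $\boldsymbol H_{\mathbb R}$.*

*Proof.* Write $F$ as an integral over pairs $(P,E'')$ and use a finite partition of unity. The part near the vertices is smooth in $(z,w)$ and satisfies (2) by Lemma 2.1.

Away from the vertices the roles of $P$ and $P''$ are symmetric. Hence the map recording $P''$ and the divisor $D=x+y$ is a smooth map to the product of the moduli stack and $X^{(2)}$. After adding auxiliary variables, we can choose local coordinates $(s,D,u)$ in which $P''$ depends only on $s$.

The integrand is then $\phi(s)a(s,D,u)$, with $a$ smooth and compactly supported. The hypothesis makes $\phi(s)$ locally integrable. So this part is a smooth function of $D$, that is, of $(z,w^2)$, and it contributes nothing to (2).

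Finally, a Hilbert space valued function is smooth if its Gram kernel is smooth near the diagonal. ∎

### 3.4 The collision of a point with its conjugate

**Lemma.** *Let $z=x+iu$ in a coordinate that is real on $C_i$. For every test half-density $\phi$, we have $R_z\phi/2|u|\to\theta_i\phi$ in $\boldsymbol H_{\mathbb R}$ as $u\to0$.*

*Proof.* Use the chart of §3.3 for the pair $z,\bar z$, in a frame adapted to the real structure. The real modifications form the sphere $|\xi|=|u|$ in $\mathfrak{su}(2)$. By Claim 3.3 and §2.2, $R_z\phi(P)$ is $2|u|$ times the spherical mean of $|G|^{1/2}\phi(P'')$. As $u\to0$, we have $P''\to P$ and $|G|\to1$, uniformly on compact sets.

The inherited spin structure differs from the one obtained by continuity by the loop
$$\mathbb{RP}^1\ni\zeta\longmapsto[\zeta-x-\xi]\in\mathbb H^\times/\mathbb R^\times=SO(3).$$
This loop is not contractible, which gives $\theta_i$. ∎

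## 4. The Liouville equation

In this section we study the possible eigenvalues. Let $\operatorname{Liou}^\epsilon(X)$ be the set of real $C^3$ sections of $|K|^{-1}\otimes\epsilon$ satisfying
$$\operatorname{Wr}\beta:=|\beta_z|^2-\beta\beta_{z\bar z}=1 .$$
Let $\beta_0$ be the untwisted solution given by $1-|z|^2$ on the uniformizing disc.

### 4.1 Opers and a maximum principle

An oper is a holomorphic operator $K^{-1/2}\to K^{3/2}$ that is locally of the form $\partial_z^2+t$.

**Lemma.**

1. *Each $\beta\in\operatorname{Liou}^\epsilon(X)$ is real analytic and is annihilated by a unique oper $S_\beta=\partial_z^2+t_\beta$. The oper determines $\beta$ up to sign.*
2. *Let $v$ be a smooth section of $|K|^{-1}\otimes\epsilon$ with values in a real Hilbert space. If $\|v_z\|^2-\langle v,v_{z\bar z}\rangle=1$, then $\|v\|\le\beta_0$.*

*Proof.* The functions $\beta$ and $\beta_{\bar z}$ have constant nonzero Wronskian in $z$. So both solve one equation $f_{zz}+tf=0$ with $t$ continuous. Comparing the two equations shows that $t$ is holomorphic where $\beta\ne0$. The zero set is a smooth curve, so $t$ is holomorphic everywhere. Analyticity follows by ellipticity.

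Thus $\beta$ is a Hermitian combination of solutions of $S_\beta$, invariant up to $\epsilon$ under monodromy. The monodromy is irreducible because $\deg K^{-1/2}<0$. Schur's lemma gives uniqueness up to sign.

For the second part put $\rho=\|v\|^2$. Then
$$\rho_{z\bar z}=4\|v_z\|^2-2,\qquad |\rho_z|^2\le4\rho\|v_z\|^2.\tag{3}$$
Hence $(\log\rho)_{z\bar z}\ge-2/\rho$, while $(\log\beta_0^2)_{z\bar z}=-2/\beta_0^2$. At a maximum of $\rho/\beta_0^2$ this gives $\rho\le\beta_0^2$. ∎

Using $S_\beta\beta=0$, one computes at $w=0$ that
$$\partial_w\partial_{\bar w}[\beta(z+w)\beta(z-w)]=-2,\qquad \partial_w^3\partial_{\bar w}[\beta(z+w)\beta(z-w)]=8t_\beta(z).\tag{4}$$
We will also use the interpolation inequality on a disc,
$$\|\beta\otimes\beta\|_{C^k}\le c_k\|\beta\|_\infty\|\beta\|_{C^k}.\tag{5}$$

### 4.2 Summability

**Proposition.** *The sum of $\|\beta\|_\infty^N$ over $\operatorname{Liou}^\epsilon(X)$ is finite for large $N$.*

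*Proof.* Let $q=S_\beta-S_{\beta'}\in H^0(K^2)$. For every $q'\in H^0(K^2)$,
$$\int_X\beta\beta'q\,\overline{q'}=\int_X\partial_z\big[(\beta\beta'_z-\beta'\beta_z)\overline{q'}\big]=0.\tag{6}$$
Fix a basis $q_1,\dots,q_n$ of $H^0(K^2)$, and put $\Delta_\beta=\det(q_i(x_j)\beta(x_j))$ on $X^n$. Then
$$\langle\Delta_\beta,\Delta_{\beta'}\rangle=n!\det\Big(\int\beta\beta'q_i\overline{q_j}\Big).$$
By (6), this vanishes when $\beta'\neq\pm\beta$. By (3) and $|\beta|\le\beta_0$, the $\beta$ are bounded in the Sobolev space $H^1$. So are the $\Delta_\beta$.

Let $\|\beta\|_\infty\ge\delta$. By (3), $\beta^2+2|z|^2$ is subharmonic, so $\int\beta^2\ge c\delta^4$. For small fixed $s>0$, the integral $\int|q|^{-s}$ is bounded on the unit sphere of $H^0(K^2)$. Hölder's inequality then gives $\int\beta^2|q|^2\ge c\delta^a$ on that sphere, with $a$ fixed. Hence $\|\Delta_\beta\|^2\ge c\delta^{an}$.

By Weyl's law, among $k$ orthonormal sections on $X^n$ one has $H^1$ norm at least $ck^{1/2n}$. So the number of $\beta$ with $\|\beta\|_\infty\ge\delta$ is polynomially bounded in $1/\delta$. ∎

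### 4.3 Invariant solutions

**Lemma.** *Restriction to $X\setminus C$ identifies the $\tau$-invariant elements of $\operatorname{Liou}^\epsilon(X)$ with $\operatorname{Liou}(Y)$.*

*Proof.* In a flat frame near an oval, an invariant section is odd under reflection. It therefore vanishes on the oval.

Conversely, let $\beta\in\operatorname{Liou}(Y)$ and write $z=x+iu$. On $u=0$ the equation gives $\beta_u=\pm2$, and its $u$-derivative gives $\beta_{uu}=0$. The odd extension is therefore $C^3$. ∎

**Remark.** Locally $\beta$ is a bilinear combination of solutions of $S_\beta$ and of $\tau^*S_\beta$. For $r=0$ it is thus a descent datum to $Y$ for the local system of the oper, as in the conjecture of [GW].

## 5. Base change

In this section we compare traces on $\boldsymbol H_{\mathbb R}$ with twisted traces on $\boldsymbol H^\epsilon$.

### 5.1 The complex spectrum

The following statement is proved in the Appendix.

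**Proposition.** *The $H_x$ are bounded on $\boldsymbol H^\epsilon$. The orthogonal complement of their common kernel is a Hilbert sum of lines $\boldsymbol H_\beta$, one for each $\beta\in\operatorname{Liou}^\epsilon(X)$, on which $H_x=\beta(x)$.*

### 5.2 The trace identity

Let $f\ge0$ be a bounded measurable section of $|K|^3$ with compact support in $X\setminus C$. Put $H_f=\int fH_x$, $R_f=\int fR_x$ and $\beta(f)=\int f\beta$. By Propositions 4.2 and 5.1, high powers of $H_f$ are Hilbert–Schmidt, with or without the twist.

**Theorem.** *For all large $N$, the operator $R_f^N$ is of trace class, and*
$$\operatorname{Tr}(R_f^N\mid\boldsymbol H_{\mathbb R})=\operatorname{Tr}(H_f^N\sigma\mid\boldsymbol H^\epsilon).$$

The proof occupies the rest of this section.

### 5.3 Closed chains of modifications

Fix a general divisor $D=x_1+\dots+x_N$ and put $x_{N+i}=\tau x_i$. Let $\mathcal M$ be the stack of closed chains
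$$P=P_0\dashrightarrow P_1\dashrightarrow\cdots\dashrightarrow P_{2N}=P$$
of modifications at $x_1,\dots,x_{2N}$. A chain is determined by its composite $\gamma$, so the order of the points is immaterial.

The map $\gamma$ comes from a map $\varphi:E\to E\otimes L$ whose determinant $d$ has divisor $D+\tau D$. Put $a=\operatorname{tr}\varphi$. The function $c=a^2/d$ determines the spectral curve
$$\pi:\Sigma=\{\mu^2-a\mu+d=0\}\longrightarrow X .$$
Let $\mathcal M^{sm}$ be the locus where $a\ne0$ and $\Sigma$ is smooth. The cover $\pi$ is ramified, so $\pi^*$ is injective on Picard groups.

By the spectral correspondence [BNR], the pairs $(E,\varphi)$ with spectral curve $\Sigma$ are the direct images of line bundles on $\Sigma$. Hence $\mathcal M^{sm}$ is a manifold, and its fibre over $c$ is
$$A=\operatorname{Pic}\Sigma/\pi^*\operatorname{Pic}X .$$
This compact group has two components, distinguished by parity of degree. Moving the base point of a chain one step is translation by a point of $\Sigma$.

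The dimension of $\mathcal M^{sm}$ is $(N-g+1)+(N+g-1)=2N$, the expected value. So the fibre product defining it is transverse, and its canonical bundle is $\bigotimes\lambda(\mathfrak a_i)\otimes\lambda_{P_i}^{-1}$.

By (1), the square of this bundle is the constant line $\bigotimes K_{x_i}$. We obtain a holomorphic volume form $\Omega$, up to sign, with values in a constant line. Since $A$ is compact, $|\Omega|$ is invariant under the identity component of $A$. By cyclic symmetry it is invariant under all of $A$.

Call a point of $\mathcal M^{sm}$ *good* if, for every ordering of the points, two conditions hold:

- all $P_i$ lie in $\mathcal B$;
- for each segment of at least $n$ steps, the Hecke correspondence of that segment is submersive over $\mathcal B\times\mathcal B$ at the given chain.

**Lemma.** *For large $N$ and almost every $D$, the good points are Zariski dense both in $\mathcal M^{sm}$ and in the locus $P_0\in\mathcal B$.*

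*Proof.* For a segment from $P$ to $P'$, the cokernel of the differential is $H^1(\operatorname{ad}P+\operatorname{ad}P')$. Its dual consists of the Higgs fields on $P$ that preserve all the lines of modification. Since $h^0(K\otimes\operatorname{ad}P)=n$, it vanishes as soon as $n$ of those lines are general.

Let $(E,L,\varphi)$ vary, with $\mathbb P(E)$ in one component of $\mathcal B$ and $\deg L=N$. For large $N$ these triples form a vector bundle over an irreducible base. The triples with $n$ marked kernel lines of $\varphi$ likewise form a vector bundle over the space of all $(E,L,\ell_1,\dots,\ell_n)$. So for a general triple any $n$ kernel lines are general. By Bertini's theorem, $d$ is reduced and $\Sigma$ is smooth.

The conditions at $P_0$ thus hold on a dense open subset of a general $A$. The conditions at the other $P_i$ are translates of these. Hence good points are dense in the total space, and so in its fibre over a general divisor of degree $2N$. Finally, $D+\tau D$ avoids a given proper subvariety for almost every $D$. ∎

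### 5.4 The traces as volumes

Split $D=D'+D''$ into two parts of large degree. Let $k_{D'}$ and $k^{\mathbb R}_{D'}$ be the kernels of the products of the $H_x$, respectively the $R_x$, over $D'$. They are fibre integrals, because the correspondences are submersive almost everywhere. Put
$$I_{\mathbb R}(D)=\iint k^{\mathbb R}_{D'}(P,P')k^{\mathbb R}_{D''}(P',P),\qquad I_{\mathbb C}(D)=\iint k_{D'}(P,P')k_{D''}(P',\sigma P).$$
The Hilbert–Schmidt property of the untwisted operators makes $\int I_{\mathbb C}(D)\prod f(x_i)$ absolutely convergent as a multiple integral. Its value is $\operatorname{Tr}(H_f^N\sigma)$.

By Fubini's theorem, each $I(D)$ is an integral over the submersive part of a fibre product of two correspondences. Its density is given by the second isomorphism in (1). Each fibre product is a real locus of $\mathcal M$.

- For $I_{\mathbb R}$ the involution is $(P,\gamma)\mapsto(\sigma P,\sigma\gamma)$. A fixed point contributes only if $P$ has no real points. Its weight is the number of spin structures preserved by $\gamma$.
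- For $I_{\mathbb C}$ the involution is $(P_i)\mapsto(\sigma P_{i+N})$. Indeed, the complexification of the real manifold $\mathcal B$ is $\mathcal B\times\mathcal B$, and $\sigma$ exchanges the factors. A fixed point is a modification $\delta:P\dashrightarrow\sigma P$ at $D$, with $\gamma=\sigma\delta\circ\delta$. Along $C$ it gives antilinear maps $v\mapsto U(x)\bar v$ in a frame of $E$. Its weight is $(-1)^{\operatorname{wind}\det U}$.

In both cases the density is $(2\pi)^{-N}|\Omega|$. The constant comes from writing $|da|^2=(2\pi)^{-1}|da\wedge d\bar a|$ on each of the $N$ spheres $P_{x_i}$. By Lemma 5.3, we may take both integrals over the real loci in $\mathcal M^{sm}$.

Both involutions cover complex conjugation of $c$. For real $c$, choose the real structure on $L$ for which $a$ and $d$ are real. It induces an involution $\tau$ of $\Sigma$. Let $\widetilde D\subset\Sigma$ be the zero set of $\mu$ above $D$. The two real loci meet the fibre $A$ in
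$$A^\tau\qquad\text{and}\qquad A_D=\{F\in A:\tau F-F=[\widetilde D]\}.$$
The set $A_D$ is empty or a coset of $A^\tau$. It remains to compare the weighted Haar measures of these two sets.

### 5.5 Comparison of the fibres

We use two theorems of Witt [Wi] on a real curve.

- A real rational function that is nonnegative on the real locus is a norm $k\bar k$, where $\bar k=\tau^*\overline k$.
- Any distribution of signs with an even number of changes on each oval is realized by a real rational function.

**Proposition.** *Both weighted measures equal $\operatorname{vol}A^\tau$ if $\Sigma$ has no real points and $L$ is orientable along every oval. Otherwise both vanish.*

*Proof.* **The case where $\Sigma$ has a real point $p$.** Every real pair $(P,\gamma)$ then has a real eigenline, so the first measure vanishes. Translation by $p$ preserves $A_D$. It twists $\det E$ by a real line bundle that is non-orientable along exactly one oval. This changes the parity of $\operatorname{wind}\det U$, so the second measure vanishes too.

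From now on $\Sigma$ has no real points. Then every real rational function on $\Sigma$ is a norm. Also, every divisor $Z$ with $Z+\tau Z=0$ has the form $\tau Z'-Z'$.

**The real fibre.** For a divisor $Z$ representing a point of $A^\tau$, write
$$\tau Z-Z=\pi^*Z_0+\operatorname{div}k .$$
Then $k\bar k=\pi^*h$, where $h$ is real and has constant sign on each oval. The involution of $P$ comes from an antilinear map with square $h$. So it has no fixed points over an oval exactly when $h<0$ there.

These signs define a homomorphism $A^\tau\to\{\pm1\}^r$, and we claim that it is onto. Choose $h$ with prescribed signs, write $\operatorname{div}h=-Z_0-\tau Z_0$, and write $\pi^*h=k\bar k$. Then $\pi^*Z_0+\operatorname{div}k$ is anti-invariant, so it has the form $\tau Z-Z$.

The bundles without real points therefore have measure $2^{-r}\operatorname{vol}A^\tau$.

The map $\gamma$ preserves all $2^r$ spin structures if it lifts to $SU(2)$ along $C$, and preserves none otherwise. A lift is $\varphi/\sqrt d$. It exists exactly when $L$ is orientable along every oval.

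**The twisted fibre.** We have $\widetilde D+\tau\widetilde D\sim\pi^*L$. If $A_D\ne\emptyset$, then applying $1+\tau$ shows that $L\sim Z_0+\tau Z_0$ for some divisor $Z_0$. So $L$ is orientable.

Conversely, if $L$ is orientable, Witt's second theorem gives such a $Z_0$. Put $Z=\widetilde D-\pi^*Z_0$. Then $Z+\tau Z$ is the divisor of a real function, hence of a norm $k\bar k$. Thus $Z-\operatorname{div}k$ is anti-invariant, and $A_D\neq\emptyset$.

Finally we compute the weight. A line fixed by $v\mapsto U\bar v$ would be a real point of $\Sigma$, so $\det(v,U\bar v)\neq0$ for $v\ne0$. With $J$ the standard symplectic matrix, this says that the numerical range of $JU$ omits $0$.

The numerical range is convex, so the two eigenvalues of $JU$ lie in an open half-plane bounded by a line through $0$. Their geometric mean in that half-plane is a continuous square root of $\det U$. Hence the weight is $+1$. ∎

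*Proof of Theorem 5.2.* We have shown that $I_{\mathbb R}(D)=I_{\mathbb C}(D)$ for almost every $D$. Integrate against $\prod f(x_i)$. When $\deg D'=\deg D''$, Tonelli's theorem shows that every high power of $R_f$ has a square integrable kernel. For general $D',D''$ we obtain the trace identity. ∎

## 6. The spectrum over the real numbers

In this section we prove Theorem 1.2.4.

### 6.1 Eigenvalues and multiplicities

For $\phi\ge0$ we have $\|R_f\phi\|^2\le\|R_f^2\phi\|\,\|\phi\|$. Iterating this and using Theorem 5.2 shows that $R_f$ is bounded. It is self-adjoint and has a compact power, so it is compact.

The $R_f$ commute. Their nonzero joint eigenvalues form a countable set of Radon measures $b$, with multiplicities $m(b)$.

The involution $\sigma$ maps $\boldsymbol H_\beta$ to $\boldsymbol H_{\tau^*\beta}$, and acts on each invariant line by a sign $s_\beta$. By Lemma 4.3 and Theorem 5.2, for all large $N$,
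$$\sum_b m(b)\,b(f)^N=\sum_{\beta\in\operatorname{Liou}(Y)}s_\beta\,\beta(f)^N .$$

Fix a compact set $\Gamma\subset X\setminus C$ with nonempty interior. By Baire's theorem there is a positive $f\in C(\Gamma)$ that separates all distinct restrictions to $\Gamma$ of the measures $b$, $\beta$ and $0$. Distinct $\beta$ have distinct nonzero restrictions, by analyticity.

An absolutely convergent identity of power sums, valid for all large $N$, determines the coefficient of each nonzero base. Letting $\Gamma$ grow, we find that the $b$ are exactly the $\beta$, and that $m(\beta)=s_\beta$. Since multiplicities are nonnegative, $m(\beta)=1$.

Choose real unit eigenvectors $\psi_\beta$, and write $\phi_\beta=\langle\phi,\psi_\beta\rangle$. For a test half-density $\phi$ and almost every $z$,
$$R_z\phi=\sum_\beta\beta(z)\phi_\beta\psi_\beta .\tag{7}$$
For $\phi\ge0$ the integrand of $R_z\phi$ is lower semicontinuous in $z$. Fatou's lemma therefore gives $\|R_z\|\le\beta_0(z)$ for every $z$.

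Now Proposition 3.3 applies to all test half-densities, so (7) holds for every $z$ by continuity. By Proposition 4.2, each $R_z$ is compact.

### 6.2 Completeness and the boundary signs

Since $z\mapsto R_z\phi$ is smooth, Sobolev embedding gives $\sum\|\beta\|_{C^4}^2|\phi_\beta|^2<\infty$ on any closed disc in $X\setminus C$. We may therefore differentiate $\langle R_{z+w}\phi,R_{z-w}\phi'\rangle$ term by term. Comparing (2) with (4) gives, for test half-densities $\phi,\phi'$,
$$\langle\phi,\phi'\rangle=\sum\phi_\beta\overline{\phi'_\beta},\qquad \langle\mathcal T(z)\phi,\phi'\rangle=\sum t_\beta(z)\phi_\beta\overline{\phi'_\beta}.\tag{8}$$
The first identity says that the $\psi_\beta$ are complete. This proves part 1.

Near $C_i$ we have $\beta(z)/2|u|\to\pm1$, according to the sign of $\beta$. Pairing Lemma 3.4 with $\psi_\beta$ proves part 2.

### 6.3 The Schwartz space

By (4) and (5), $|t_\beta(z)|\le c\|\beta\|_{C^4}$. So $(t_\beta(z)\phi_\beta)$ is square summable, and (8) gives
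$$(\mathcal T(z)\phi)_\beta=t_\beta(z)\phi_\beta .$$
The $\psi_\beta$ are real, so $\mathcal T(z)$ equals its formal transpose. Hence $\mathcal T(z)\psi_\beta=t_\beta(z)\psi_\beta$ as distributions.

Let $\mathcal S(\boldsymbol H_{\mathbb R})$ consist of the $\phi$ such that $(p(S_\beta)\phi_\beta)$ is square summable for every polynomial $p$ on the affine space of opers. It contains the $\psi_\beta$. By iterating the last identity, it also contains all test half-densities.

The Hamiltonians act diagonally on this space. In conjugate coordinates $\mathcal T(z)^*=\mathcal T(\tau z)$, because each $\beta$ is $\tau$-invariant. The space is the intersection of the maximal domains of these diagonal operators, so it equals the domain of the adjoint action. The action is thus self-adjoint in the sense used in [BS]. This proves part 3. ∎

## 7. Appendix: the complex spectrum

Here we prove Proposition 5.1.

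### 7.1 Sections of ruled surfaces

The *degree* of a section of $P$ is the degree $m$ of its normal bundle $M$. For $m\ge1$ put $V_M=H^1(M^{-1})$. Let $\mathcal P_m\to\operatorname{Pic}^m X$ be the bundle with fibres $\mathbb P(V_M)$. It has dimension $2g-2+m$. Extensions $0\to\mathcal O\to E\to M\to0$ define a rational map $p_m:\mathcal P_m\dashrightarrow\mathcal B$, whose fibres are the sections of degree $m$.

Let $\mathcal B_+$ and $\mathcal B_-$ be the components where $m\equiv g$ and $m\equiv g-1\pmod 2$. Write $\boldsymbol H^\epsilon=\boldsymbol H_+\oplus\boldsymbol H_-$ accordingly. The $H_x$ exchange these summands.

Every ruled surface has a section of degree at most $g$ [Na]. A dimension count then shows that $p_{g-1}$ is generically finite onto $\mathcal B_-$. It also gives a dense Zariski open set $\mathcal U\subset\mathcal B_+$ over which the least degree of a section is $g$ and $p_g$ is a proper submersion with curves as fibres.

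These fibres are connected. Indeed, each is the locus of line bundles $B$ of the appropriate degree for which
$$H^0(E\otimes B^{-1}(Z))\longrightarrow E\otimes B^{-1}(Z)|_Z$$
is not injective, where $Z$ is a large reduced divisor. The source is an extension of Picard bundles and has ample dual. The target is a sum of algebraically trivial line bundles. By [FL], such a degeneracy locus is connected when its expected dimension is positive, and here that dimension is one.

### 7.2 Boundedness and the possible eigenvalues

All modifications of a bundle in $\mathcal U$ are stable. So for $\phi\in C_c^\infty(\mathcal U)$, the half-density $H_x|\phi|$ is continuous with compact support on the orbifold of stable bundles. Proposition 3.3 therefore applies.

For real $\phi$ of norm one, (2) says that $v(x)=H_x\phi$ satisfies the hypothesis of Lemma 4.1(2). Hence $\|H_x\phi\|\le\beta_0(x)$. Positivity and symmetry of the untwisted kernel extend this bound to all of $\boldsymbol H^\epsilon$.

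By the spectral theorem, realize $\boldsymbol H^\epsilon$ as an $L^2$ space on which $H_x$ is multiplication by a real function $\omega\mapsto\beta_\omega(x)$, with $|\beta_\omega|\le\beta_0$. Let $\phi\in C_c^\infty(\mathcal U)$. Smoothness of $H_x\phi$ shows that $\beta_\omega$ is smooth for almost every $\omega$ with $\phi(\omega)\ne0$, and that $\|\beta_\omega\|_{C^2}\phi(\omega)\in L^2$.

By (5), $\operatorname{Wr}\beta_\omega(z)\,\phi(\omega)$ is an $L^2$ limit of difference quotients of $H_xH_y\phi$, so it lies in $\boldsymbol H_+$. By (2) it equals $\phi$. Thus $\beta_\omega\in\operatorname{Liou}^\epsilon(X)$, which is a countable set.

Let $\phi$ run through a countable dense family. We obtain
$$\boldsymbol H^\epsilon=\boldsymbol N\oplus\widehat{\bigoplus}_\beta\boldsymbol H_\beta,$$
where $\boldsymbol N$ is invariant and orthogonal to $\boldsymbol H_+$. Such a subspace is killed by every $H_x$. It remains to prove that $\dim\boldsymbol H_\beta=1$.

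### 7.3 The Whittaker transform

Let $m\in\{g-1,g\}$. On an extension, $\operatorname{ad}P$ has graded pieces $M^{-1},\mathcal O,M$. Also $\lambda(M^{-1})=\det V_M^*=\lambda(KM)$. So a half-density $\phi$ pulls back to a density $\Phi$ on $V_M$ with values in
$$\Lambda_M=|\lambda(M)\otimes\lambda(\mathcal O)\otimes\lambda(KM)^{-1}|\otimes\epsilon(M).$$
In linear coordinates, $\Phi(ce)=|c|^{-2m}\Phi(e)$.

Take its Fourier transform with kernel $e^{2i\operatorname{Im}\langle s,e\rangle}$. The result is homogeneous of degree $2-2g$ on $V_M^*=H^0(KM)$.

A section $s$ with divisor $\sum x_j$ gives maps $K^{-1}\to M$ and $\mathcal O\to KM$. Their exact sequences identify $\Lambda_M$ with $\bigotimes|K_{x_j}|^{-1}\otimes\epsilon_{x_j}$, up to the fixed line $|\lambda(K^{-1})|\otimes\epsilon(K)$. The transform is thus a section $W_\phi$ on $X^{(n)}$ for $m=g-1$, and on $X^{(n+1)}$ for $m=g$. It is smooth when $\phi\in C_c^\infty(\mathcal U)$.

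We use a consequence of Bochner's formula for spherical harmonics: the Fourier transform is unitary on functions on $\mathbb C^k$ that are homogeneous of degree $-k$, normed in $L^2$ of the sphere.

For $m=g-1$ we are in this degree. So $\phi\mapsto W_\phi$ is a continuous injection of $\boldsymbol H_-$ into $L^2_{loc}$ of the locus $H^0(M)=0$.

**Lemma.** *Let $\psi\in\boldsymbol H_+$. Suppose that its pullback $\Psi$ is locally integrable and that $W_\psi$ is continuous. Then $W_{H_x\psi}(D)=W_\psi(D+x)$.*

*Proof.* Put $M'=M(-x)$. The fibre of $V_M\to V_{M'}$ over an extension is an affine line. It parametrizes the modifications of that extension at the points above $x$ that lie off the given section.

The sheaf $\mathfrak a$ has graded pieces $M^{-1},\mathcal O,M'$. So (1) identifies the pullback of $H_x\psi$ with the integral of $\Psi$ along these lines, under $\Lambda_M=\Lambda_{M'}\otimes|K_x|^{-1}\otimes\epsilon_x$.

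The Fourier transform turns this integral into restriction to $H^0(KM')$. To justify this, insert $e^{-\varepsilon|t|^2}$ along the lines and let $\varepsilon\to0$. Dominated convergence applies on one side because $H_x|\psi|\in L^2$, and on the other by continuity and homogeneity. ∎

### 7.4 Uniqueness

By Lemma 7.3, $W_{H_{x_0}\psi}(x_1+\dots+x_n)$ is symmetric in $x_0,\dots,x_n$ for $\psi\in C_c^\infty(\mathcal U)$. By continuity this holds for all $\psi\in\boldsymbol H_+$.

If $\psi_++\psi_-\in\boldsymbol H_\beta$, then $H_x\psi_\pm=\beta(x)\psi_\mp$. So $\beta(x_0)W_{\psi_-}(x_1+\dots+x_n)$ is symmetric, and $W_{\psi_-}$ is a multiple of $\prod\beta(x_j)$. Hence $\dim\boldsymbol H_\beta\le1$.

It also follows that for $\phi\in C_c^\infty(\mathcal U)$,
$$W_\phi=\sum_\beta c_\beta W_\beta,\qquad W_\beta:=\prod_{j=0}^n\beta(x_j),\tag{9}$$
with convergence in $L^2_{loc}$ on a dense open set.

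### 7.5 Existence

Fix $\beta\in\operatorname{Liou}^\epsilon(X)$, and let $\Psi$ be the inverse Fourier transform of $W_\beta$. We show that it is the pullback of an element of $\boldsymbol H_+$.

**Step 1: $\Psi$ is square integrable on $\mathcal P_g$.** Let $j$ be the Jacobian of $X^{n+1}\to X^{(n+1)}$. By Cramer's rule, $|\nabla W_\beta|\le c/|j|$. Volume pulls back with the factor $|j|^2$, so the continuous section $W_\beta$ lies in $H^1$.

Its first derivatives in $s$ are homogeneous of degree $1-2g=-\dim V_M$. By unitarity, $e_i\Psi$ is square integrable on the sphere for each coordinate $e_i$. By homogeneity, $\Psi$ has no part supported at $e=0$. It is real, since $W_\beta$ is real and even in $s$.

**Step 2: a differential equation.** Let $\mathcal J\subset\operatorname{Pic}^gX$ be a ball on which $h^0(M)=1$, with coordinates $u$. Let $f$ be a holomorphic family of generators of $H^0(M)$. For an oper $S$, put
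$$\mathcal D=\sum_{j=0}^n\operatorname{Res}_{x_j}(f/s)\,S_{x_j},\qquad \operatorname{Res}_{x_j}(f/s)\in K_{x_j}^{-2}.$$
By the residue theorem, $\mathcal D$ does not depend on $S$.

Applied to a symmetric holomorphic section, $\mathcal D$ gives a symmetric section with at most simple poles on the diagonals, hence with no poles. So it is a nonzero holomorphic operator $\mathcal O(1-g)\to\mathcal O(-g)$ of order two on $\mathcal J\times\mathbb P^{2g-2}$.

Taking $S=S_\beta$ shows that $\mathcal DW_\beta$ is supported on the discriminant. It lies in $H^{-1}_{loc}$, and a complex hypersurface has zero capacity. Hence $\mathcal DW_\beta=0$. By (9), also $\mathcal DW_\phi=0$ for all $\phi\in C_c^\infty(\mathcal U)$.

**Step 3: the Fourier transform of the equation.** Let $\mathrm{Eu}$ be the Euler field. Locally $\mathcal D$ lifts to an operator of order two and weight $-1$ on $\mathcal J\times(\mathbb C^{2g-1}\setminus0)$. Two lifts differ by a first order operator composed with $\mathrm{Eu}+g-1$.

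These differences form a sum of line bundles $\mathcal O(k)$. Their $H^1$ vanishes because $2g-2\ge2$, so a global lift exists.

By Hartogs' theorem the lift is a combination of terms $s\,\partial_s^2$, $\partial_s\partial_u$ and $\partial_s$, with coefficients depending on $u$. By homogeneity, the equations of Step 2 hold across $s=0$.

The Fourier transform of the lift is therefore a holomorphic operator of *first* order that kills $\Psi$ and every pullback $\Phi$. Since it kills every $\Phi$, its vector field is tangent to the fibres over $\mathcal U$.

This field is not everywhere proportional to $\mathrm{Eu}$. Otherwise the operator would be a linear function times $\mathrm{Eu}+g$, and $\mathcal D$ would vanish.

**Step 4: descent.** Divide $\Psi$ locally by a real nonvanishing pullback. The quotient is real and is killed by the vector field, hence also by its conjugate. On almost every fibre of $p_g$, it is locally constant off a discrete set. The fibres are connected curves, so $\Psi=p_g^*\psi$ for a measurable half-density $\psi$.

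Let $\varkappa$ be a Kähler form on $\mathcal P_g$. The fibres over $\mathcal U$ have constant area, so $\int|\psi|^2$ is proportional to $\int p_g^*|\psi|^2\wedge\varkappa$.

The map $\lambda_P\to\Omega^n_{\mathcal P_g}$ used in this integral is induced by the connecting map $H^0(M)\to T\mathcal P_g$. It is holomorphic wherever $H^1(M)=0$. The complement has codimension two, so the map extends to $\mathcal P_g$ and is bounded. Step 1 now gives $\psi\in\boldsymbol H_+$.

By Lemma 7.3 and injectivity of $W$, we have $H_x\psi=\beta(x)\psi'$ with $\psi'\ne0$ independent of $x$. A nonzero component of $\psi'$ in some $\boldsymbol H_{\beta'}$ forces $\beta'=\pm\beta$. The operator equal to $\pm1$ on $\boldsymbol H_\pm$ exchanges $\boldsymbol H_\beta$ and $\boldsymbol H_{-\beta}$. Hence $\boldsymbol H_\beta\neq0$. ∎
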